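\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\bbr}{\mathbb R}
\newcommand{\bbt}{\mathbb T}
\newcommand{\bbs}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\jx}{\langle\xi\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\sech}{sech}

\title[Vanishing viscosity limit to curved discontinuities]
{Vanishing viscosity limit to curved shocks and contact discontinuities of arbitrary strength for the multi-dimensional compressible Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

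\begin{document}

\begin{abstract}
Consider a compressible Euler flow in dimension $d\ge2$ which jumps across finitely many disjoint curved fronts and is analytic on each side near the fronts. We prove that, on a short time interval independent of the viscosity, this flow is a limit of smooth Navier-Stokes solutions if and only if it satisfies the entropy condition. The fronts may be shocks, vortex sheets or entropy waves of any strength, and the gas may be isentropic or heat-conducting. No Evans function, Lopatinski or other stability condition is assumed. The result for shocks extends to general hyperbolic-parabolic systems. The proof constructs exponentially accurate layers by solving the equations in the direction normal to the front.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega=\bbr\times\bbt^{d-1}$, $d\ge2$, with points $x=(x_1,x')$. This paper concerns the limit $\eps\to0$ in the compressible Navier-Stokes equations
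\begin{equation}\label{NS}
\begin{cases}
\rho_t+\div(\rho u)=0,\\
(\rho u)_t+\div(\rho u\otimes u)+\nabla p=\eps\div\bbs,
\end{cases}
\qquad \bbs=\mu(\nabla u+\nabla u^\top)+\lambda(\div u)I,
\end{equation}
for the density $\rho>0$ and the velocity $u=(u_1,u')$. We treat two models together. In the \emph{isentropic system}, $p=\rho^\gamma/\gamma$ with $\gamma\ge1$. In the \emph{full system}, $p=\rho\theta$, where $\theta>0$ is the temperature, and we add the equation
\begin{equation}\label{NSF}
(\rho E)_t+\div\big((\rho E+p)u\big)=\eps\div(\bbs u+\kappa\nabla\theta),\qquad E=c_v\theta+\tfrac12|u|^2,
\end{equation}
with a constant $c_v>0$. The transport coefficients are real-analytic functions of $\rho$, or of $(\rho,\theta)$, for example constants, and
\begin{equation}\label{VIS}
\mu>0,\qquad 2\mu+d\lambda\ge0,\qquad \kappa>0 .
\end{equation}
We write $U=(\rho,w)$, where $w=u$ or $w=(u,\theta)$. For $\eps=0$ these systems are the compressible Euler equations.

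In several dimensions the entropy condition does not single out one weak solution of the Euler equations, even for planar Riemann data \cite{CDK}. One would therefore like to know which discontinuous Euler flows are limits of viscous flows. The basic case is a flow that is smooth outside finitely many moving surfaces.

In one dimension, Hoff and Liu \cite{HL} and Xin \cite{X} justified the limit for a shock and for a rarefaction wave. Goodman and Xin \cite{GX} treated piecewise smooth solutions with noninteracting weak shocks. Rousset \cite{R} extended their theorem to strong shocks whose viscous profiles are assumed to be spectrally stable. For isentropic flows there are also results for general classes of data \cite{CP,KV,CKV}.

In several dimensions, Li, Wang and Wang \cite{LWW1,LWW2} constructed Navier-Stokes solutions that converge to a planar rarefaction wave of any strength. They named the corresponding problems for shocks and contact discontinuities as open in \cite{LWW1}. Planar shocks of small strength were recently treated by Chen, Cheng, Vasseur and Wang \cite{CCVW} and, building on Huang and Xu \cite{HX}, by Y.~Wang \cite{W}. For curved shocks the closest result is that of Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ1,GMWZ2}. It allows any strength, but it assumes that the viscous profiles satisfy a uniform Evans condition. This condition has been tested numerically for certain gases \cite{HLZ}, and to our knowledge it has not been proved for shocks of all strengths. For contact discontinuities, Kang, Vasseur and Wang \cite{KVW} treated a planar front without slip. When there is slip, a proof based on stability is not to be expected. Supersonic vortex sheets in two dimensions are weakly stable \cite{CS}, but smooth inviscid shear layers have unstable modes at every Mach number \cite{WWWZ}.

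We show that for analytic fronts the limit can be justified, locally in time, with no stability assumption. We first describe the Euler flows in question. Put $y=(t,x')$ and $Y=[0,T_0]\times\bbt^{d-1}$.

\begin{definition}\label{def}
A weak solution $U^e$ of the Euler equations on $[0,T_0]\times\Omega$ has \emph{analytic fronts} $\Gamma_i=\{x_1=\psi_i(y)\}$ if $\psi_1<\psi_2<\cdots$ are finitely many real-analytic functions on $Y$ and the following hold.
\begin{enumerate}
\item[(i)] $U^e$ takes values in a compact subset of the state space and is smooth off the fronts. For some constant states $U_\pm$, the function $U^e-U_\pm$ and all its derivatives belong to $C([0,T_0];L^2)$ on the set where $\pm x_1$ is large.
\item[(ii)] Near $\Gamma_i$ one has $U^e=U_i^\pm$ for $\pm(x_1-\psi_i)>0$, where $U_i^\pm$ are real-analytic in a neighborhood of $\Gamma_i$. Moreover $U_i^+\ne U_i^-$ at every point of $\Gamma_i$.
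\end{enumerate}
\end{definition}

On a front $x_1=\psi(y)$, let $n=(1,-\nabla'\psi)$ and let $\fm=\rho^\pm(u^\pm\cdot n-\psi_t)/|n|$ be the mass flux. We check in Section 2 that there are only two cases. Either $\fm\equiv0$, and the front is a \emph{contact discontinuity}, or $\fm$ never vanishes, and the front is a \emph{shock}. A shock satisfies the \emph{entropy condition} if it compresses the gas, that is, if $\fm(\rho^+-\rho^-)>0$.

Such flows are plentiful. For instance, take any analytic $\psi$ and any analytic traces that satisfy the Rankine-Hugoniot relations of a shock. The Cauchy-Kovalevskaya theorem gives $U^\pm$, and a cut-off of the initial values extends these to a flow on $\Omega$ for a short time. See \cite{T,H} for the Cauchy problem with piecewise analytic data.

Set $\delta_i=|x_1-\psi_i(y)|$ and
\[
h_i=\eps\ \text{ if $\Gamma_i$ is a shock},\qquad h_i=\eps^{1/3}\ \text{ if $\Gamma_i$ is a contact discontinuity},
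\]
and let $h_*=\max_i h_i$. Our main result is the following.

\begin{theorem}\label{thm1}
Consider the isentropic or the full system under \eqref{VIS}, and let $U^e$ be an Euler flow with analytic fronts.

{\rm(1)} Suppose that every shock of $U^e$ satisfies the entropy condition. Then there are $T\in(0,T_0]$ and $\eps_0,c,C>0$ such that, for $0<\eps<\eps_0$, the Navier-Stokes equations have a smooth solution $U^\eps$ on $[0,T]\times\Omega$, with values in a fixed compact subset of the state space, for which
\begin{equation}\label{rate}
|U^\eps-U^e|\le C\Big(h_*+\sum_ie^{-c\delta_i/h_i}\Big),\qquad
\sup_{0\le t\le T}\|(U^\eps-U^e)(t)\|_{L^2(\Omega)}\le Ch_*^{1/2}.
\end{equation}

{\rm(2)} Conversely, suppose that for some $T>0$ and some sequence $\eps\to0$ there are smooth Navier-Stokes solutions, with values in a fixed compact subset of the state space, that converge to $U^e$ a.e.\ in $[0,T]\times\Omega$. Then every shock of $U^e$ satisfies the entropy condition.
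\end{theorem}

If all fronts are shocks, the rate is thus $\eps$ away from the fronts and $\eps^{1/2}$ in $L^2$.

The proof for shocks uses little of the structure of gas dynamics. Consider a system
\begin{equation}\label{GS}
\mathcal N(U):=\partial_tf_0(U)+\sum_{j=1}^d\partial_jf_j(U)-\eps\sum_{j,k=1}^d\partial_j\big(B_{jk}(U)\partial_kw\big)=0
\end{equation}
with real-analytic coefficients, for $U=(\rho,w)$ in an open subset of $\bbr^{q_1}\times\bbr^{q_2}$, $q_1\ge0$. Superscripts $I$ and $II$ denote the first $q_1$ and the last $q_2$ components. We assume a standard hyperbolic-parabolic structure.

\smallskip
{\bf(S)} The first $q_1$ rows of $B_{jk}$ vanish, $f_0'(U)$ is invertible, and $f_0'(U)^{-1}\mathcal N(U)$ equals
\begin{equation}\label{SF}
\partial_tU+\sum_jA_j(U)\partial_jU-\eps\Big(0,\ \sum_{j,k}C_{jk}(U)\partial_j\partial_kw+Q(U)(\nabla U,\nabla U)\Big)
\end{equation}
with $Q(U)$ bilinear. There is a smooth symmetric positive definite matrix $A_0(U)=\operatorname{diag}(A_0^I,A_0^{II})$ such that each $A_0A_j$ is symmetric and the form $\sum_{j,k}X_j\cdot A_0^{II}C_{jk}X_k$ is positive definite on $(\bbr^{q_2})^d$.
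\smallskip

Both Navier-Stokes systems satisfy (S), with $A_0=\operatorname{diag}(p_\rho/\rho,\rho I)$ and $A_0=\operatorname{diag}(p_\rho/\rho,\rho I,c_v\rho/\theta)$ respectively. Indeed, the principal part of $\div\bbs$ is $\mu\Delta u+(\mu+\lambda)\nabla\div u$, and $\mu+\lambda\ge0$ by \eqref{VIS}.

On a front of a solution of \eqref{GS} with $\eps=0$, put
\[
F(y,U)=\sum_jn_jf_j(U)-\psi_tf_0(U),\qquad B(y,U)=\sum_{j,k}n_jn_kB_{jk}(U).
\]
Let $U^\pm_0(y)$ be the two traces. The Rankine-Hugoniot relations say that $F(y,U_0^+)=F(y,U_0^-)=:F^*(y)$. A viscous profile is a solution $\bar U=(\bar\rho,\bar w)(y,\zeta)$ of
\begin{equation}\label{prof}
B(y,\bar U)\partial_\zeta\bar w=F(y,\bar U)-F^*(y),\qquad \bar U(y,\pm\infty)=U_0^\pm(y).
\end{equation}
By (S), the block $B^{II}$ is invertible. Hence \eqref{prof} reduces to an ordinary differential equation for $\bar w$ wherever $\partial_\rho F^I$ is invertible.

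\smallskip
{\bf(P)} There are profiles $\bar U(y,\cdot)$ that depend continuously on $y\in Y$ in $L^\infty(\bbr)$, and $\partial_\rho F^I$ is invertible on the closure of each orbit. The end states are hyperbolic rest points of the reduced equation. The unstable manifold of $U^-_0$ and the stable manifold of $U_0^+$ have dimensions that add up to $q_2+1$, and they meet transversally along the orbit.

\begin{theorem}\label{thm2}
Assume {\rm(S)}. Let $U^e$ be a solution of \eqref{GS} with $\eps=0$ that has analytic fronts, each of which satisfies {\rm(P)}. Then the conclusion of Theorem \ref{thm1}\,{\rm(1)} holds for \eqref{GS}, with all $h_i=\eps$.
\end{theorem}

Thus, for analytic shocks, a transversal viscous profile is enough. The profile may be spectrally unstable, and the inviscid shock may violate Majda's stability condition \cite{M}.

The scope of these theorems is limited in three ways. The time $T$ depends on the analytic bounds of $U^e$ and may be smaller than $T_0$. The fronts may not meet. As in \cite{GX,GMWZ2,LWW1}, the viscous initial data are prepared; Proposition \ref{prop31} says how far they may be varied. When the Evans condition holds, \cite{GMWZ2} covers Sobolev regularity and the whole lifespan of the shock, and our results do not contain that theorem.

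The idea of the proof is as follows. Around a layer of width $h$, the energy method gives only the growth bound $e^{Ct/h}$, and for an unstable layer nothing better is true. This growth is harmless for $t<c/C$ if the approximate solution has an error of size $e^{-c/h}$. To reach that accuracy we keep the front fixed, prescribe data \emph{on the front}, and solve in the normal direction. No initial-boundary value problem arises, and so no stability condition is needed. In the resulting fixed point problem, each lost derivative comes either with an integration or with a factor $h$. We may therefore iterate about $c/h$ times in analytic norms truncated at order $c/h$. Finally, an energy estimate with an exponential weight shows that the larger errors made away from the fronts do not reach the layers before time $T$.

Several tools are borrowed. The leading ansatz at a shock is that of \cite{GX}. Stopping an analytic iteration after $O(1/h)$ steps is familiar from averaging theory \cite{N}, and the majorant series is of the kind used for the Goursat problem in \cite{Wa}. Analyticity replaces stability in the work of Sammartino and Caflisch on Prandtl layers \cite{SC}. For incompressible fluids, analytic vortex sheets were obtained as limits of thin layers in \cite{BP,EFM}, and \cite{EFM} describes the layer by a moving foliation, as we do for contact discontinuities. Exponentially small errors are also used to offset exponential growth in \cite{CCVW}, where the smallness is a hypothesis on the data.

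Section 2 constructs the layers and the approximate solution. Section 3 sets up the perturbation problem and derives both theorems from an a priori estimate, which is proved in Section 4.

Throughout, $s=d+3$, and $c,C$ are positive constants independent of $\eps$. We fix an even function $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$, and we put $\vartheta_\pm(\zeta)=\frac12(1\pm\tanh\zeta)$.

\section{Construction of the Solution Profile}

We first check that a front of a gas flow is either a shock or a contact discontinuity. Write $[\cdot]$ for the jump. Where $\fm\neq0$, the Rankine-Hugoniot relations give
\[
[u]=\fm[1/\rho]\,n/|n|,\qquad [p]=-\fm^2[1/\rho],
\]
and, for the full system, $c_v[\theta]+\frac12(p^++p^-)[1/\rho]=0$. At a boundary point of $\{\fm=0\}$ these relations hold by continuity and force $[U]=0$, which is excluded. Hence $\{\fm=0\}$ is open and closed in $Y$. The same relations show that $[\rho]$ never vanishes on a shock. On a contact discontinuity, $u^\pm\cdot n=\psi_t$ and $[p]=0$.

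Until Section 2.4 we fix one front and drop the index $i$. Our goal is the following proposition, in which $\partial^\alpha$ denotes derivatives in $(t,x)$.

\begin{proposition}\label{prop21}
Suppose either that the front satisfies {\rm(P)} and $h=\eps$, or that it is a contact discontinuity and $h=\eps^{1/3}$. Then there are $T_1,\ell_1>0$ and, for small $\eps$, a smooth function $U^{\rm loc}$ on $\{0\le t\le T_1,\ \delta\le\ell_1\}$, with values in a fixed compact subset of the state space, such that
\begin{align}
|\partial^\alpha\mathcal N(U^{\rm loc})|&\le Ce^{-c/h},&&|\alpha|\le s,\label{loc1}\\
|\partial^\alpha(U^{\rm loc}-U^e)|&\le C(h+\delta)^{-|\alpha|}\big(h+e^{-c\delta/h}\big),&&|\alpha|\le s+2,\ \ \delta>0.\label{loc2}
\end{align}
\end{proposition}

\subsection{Truncated Analytic Norms}

We work with functions of $(y,\xi)$, where $\xi$ is a normal coordinate that vanishes on the front. Put
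\[
\zeta=\xi/h=\sinh z,\qquad \jx=(h^2+\xi^2)^{1/2}=h\cosh z,
\]
and introduce the commuting vector fields
\[
Z_0=\partial_t,\qquad Z_1=\jx\partial_\xi=\partial_z,\qquad Z_j=\partial_{j}\quad(2\le j\le d).
\]
Note that $\partial_\zeta=h\partial_\xi=(\sech z)Z_1$. At a contact discontinuity we use all multi-indices $\alpha=(\alpha_0,\dots,\alpha_d)$. \emph{At a shock we use only those with $\alpha_1\le s+2$.} This convention holds in all definitions below.

For a positive function $g$, we write $f=\cO(g)$ if
\[
|Z^\alpha f|\le Cg\,|\alpha|!\,r^{-|\alpha|}\quad\text{for all }\alpha
\]
for $t\ge0$ and $|\xi|$ small, where $C$, $r$ and the region do not depend on $h$. Such bounds are preserved by products. Since $Z_1\int_0^\xi f=\jx f$ and $\jx e^{-c|\zeta|}\le Ch$, we also have
\begin{equation}\label{intO}
f=\cO(e^{-c|\zeta|}+h)\quad\Longrightarrow\quad\int_0^\xi f\,d\xi=\cO(h).
\end{equation}

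Let
\[
\varphi(\sigma)=\sum_{k\ge0}\frac{\sigma^k}{(k+1)^2}=\int_0^1\frac{-\ln\tau}{1-\tau\sigma}\,d\tau .
\]
The Taylor coefficients of $\varphi^2$ are at most those of $16\varphi$, and those of $\varphi$ are at most those of $4\varphi'$. Together with the integral formula, this gives for $0\le\sigma\le\frac12$
\begin{equation}\label{phi}
(\varphi^2)^{(k)}\le16\varphi^{(k)},\qquad \tfrac14\varphi^{(k)}\le\varphi^{(k+1)}\le2(k+1)\varphi^{(k)},\qquad \varphi^{(k)}\ge\frac{k!}{(k+1)^2}\ge\frac29 .
\end{equation}
Let $R,L\ge1$ be large parameters, and set
\[
T_1=\frac1{4RL},\qquad \xi_0=\frac1{4RL^2},\qquad \Pi=\{0\le t\le T_1,\ |\xi|\le\xi_0\},\qquad\sigma=R(Lt+L^2|\xi|).
\]
We always assume $h\le\xi_0$. With the weights
\[
\omega_\alpha=L^{\alpha_0}R^{|\alpha|}\varphi^{(|\alpha|)}(\sigma),\qquad
\omega'_\alpha=L^{\alpha_0}R^{|\alpha|+1}\varphi^{(|\alpha|+1)}(\sigma),
\]
we define, for smooth $f$ on $\Pi$,
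\[
\|f\|_m=\max_{|\alpha|\le m}\sup_\Pi\frac{|Z^\alpha f|}{\omega_\alpha},\qquad
\|f\|'_m=\max_{|\alpha|\le m}\sup_\Pi\frac{|Z^\alpha f|}{\omega'_\alpha}.
\]
Until $R$ and $L$ are fixed, \emph{all constants are independent of $R$, $L$, $m$ and $h$}. If $f=\cO(g)$ and $R\ge2/r$, the last bound in \eqref{phi} gives
\begin{equation}\label{base}
\|f\|_m\le C\sup_\Pi g,\qquad |Z^\alpha f|\le CR^{-1}g\,\omega_\alpha\quad(\alpha\ne0).
\end{equation}

\begin{lemma}\label{lem21}
The following estimates hold.

{\rm(1)} $\|fg\|_m\le C\|f\|_m\|g\|_m$ and $\|fg\|'_m\le C\|f\|_m\|g\|'_m$.

{\rm(2)} $\|\partial_tf\|'_{m-1}\le L\|f\|_m$. For $j\ge2$, and also for $j=1$ at a contact discontinuity,
\[
\|Z_jf\|'_{m-1}\le\|f\|_m,\qquad \|Z_jf\|_{m-1}\le2Rm\|f\|_m.
\]

{\rm(3)} $\|\int_0^tf\,dt\|_m\le L^{-1}\|f\|'_m$ and $\|\int_0^\xi f\,d\xi\|_m\le CL^{-2}\|f\|'_m$.

{\rm(4)} Let $\bar f=\cO(1)$ take values in a fixed compact set, and let $G$ be real-analytic near that set. There is $\eta_0>0$ such that, for $R$ large and $\|v\|_m,\|\tilde v\|_m\le\eta\le\eta_0$,
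\begin{gather*}
\|G(\bar f+v)\|_m\le C,\qquad\|G(\bar f+v)-G(\bar f+\tilde v)\|_m\le C\|v-\tilde v\|_m,\\
\|G(\bar f+v)-G(\bar f+\tilde v)-G'(\bar f)(v-\tilde v)\|_m\le C\eta\|v-\tilde v\|_m .
\end{gather*}
\end{lemma}

\begin{proof}
Let $k=|\alpha|$. Since $\sum_{|\beta|=i}\binom\alpha\beta=\binom ki$, we have
\[
\sum_{\beta\le\alpha}\binom\alpha\beta\omega_\beta\omega_{\alpha-\beta}=L^{\alpha_0}R^k(\varphi^2)^{(k)}\le16\omega_\alpha .
\]
In the same way, $\varphi\varphi'=\frac12(\varphi^2)'$ gives $\sum\binom\alpha\beta\omega_\beta\omega'_{\alpha-\beta}\le8\omega'_\alpha$. This proves (1). Part (2) follows from the definitions and \eqref{phi}.

For the time integral in (3), use $\int_0^t\omega'_\alpha\,dt\le\omega_\alpha/L$ if $\alpha_0=0$, and $\omega'_{\alpha-e_0}=\omega_\alpha/L$ if $\alpha_0\ge1$. For the normal integral, use $|\int_0^\xi\omega_\alpha'\,d\xi|\le\omega_\alpha/L^2$ if $\alpha_1=0$. If $\alpha_1\ge1$, then $Z^\alpha\int_0^\xi f=Z^{\alpha-e_1}(\jx f)$ and $\omega'_{\alpha-e_1}=\omega_\alpha$. Since $Z_1\jx=\xi$ and $Z_1\xi=\jx$, we have $\|\jx\|_m\le9\xi_0\le CL^{-2}$, and (1) applies.

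For (4), form at any point the Taylor series of $\bar f$ in the variables $(t,z,x')$, keeping only the multi-indices in use. On a polydisc of fixed small radius it converges and takes values in a small complex neighborhood of the compact set. The derivatives in use of $(\partial^\beta G)(\bar f)$ at the point do not change when $\bar f$ is replaced by this series. Cauchy's inequalities and \eqref{base} therefore give $\|(\partial^\beta G)(\bar f)/\beta!\|_m\le C^{|\beta|+1}$ for all $\beta$. Now expand $G(\bar f+v)$ in powers of $v$ and apply (1).
\end{proof}

The next lemma replaces the contraction principle when each step loses two derivatives.

\begin{lemma}\label{lem22}
Let $|\cdot|_m$ be norms that increase with $m$. Suppose that a map $\mathcal T$ satisfies $|\mathcal T0|_N\le\eta/2$ and
\[
|\mathcal Tv-\mathcal T\tilde v|_{m-2}\le\tfrac12|v-\tilde v|_m\qquad\text{whenever }2\le m\le N,\quad|v|_m,|\tilde v|_m\le\eta .
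\]
Then there is $v$ such that, for $m\le N/2$,
\[
|v|_m\le2|\mathcal T0|_N,\qquad|\mathcal Tv-v|_m\le2^{1-N/4}|\mathcal T0|_N.
\]
\end{lemma}

\begin{proof}
Let $v^k=\mathcal T^k0$. By induction, $|v^{k+1}-v^k|_{N-2k}\le2^{-k}|\mathcal T0|_N$ and $|v^k|_{N-2k},|v^{k+1}|_{N-2k}\le2|\mathcal T0|_N\le\eta$ as long as $2k\le N$. Take $v=v^k$ with $k=\lfloor N/4\rfloor$.
\end{proof}

\subsection{Shock Layer}

\begin{lemma}\label{lem23}
For both Navier-Stokes systems, every shock front that satisfies the entropy condition satisfies {\rm(P)}.
\end{lemma}

\begin{proof}
After a reflection in $x_1$ we may assume $\fm>0$. Let $u_\nu=(u\cdot n-\psi_t)/|n|$, and let $u_\tau$ be the part of $u$ orthogonal to $n$. The first equation of \eqref{prof} is $\rho u_\nu=\fm$, so $\partial_\rho F^I=|n|u_\nu>0$. The other equations are
\begin{align*}
\mu|n|\,\partial_\zeta u_\tau&=\fm(u_\tau-u_\tau^-),\\
(2\mu+\lambda)|n|\,\partial_\zeta u_\nu&=\fm(u_\nu-u_\nu^-)+p-p^-,\\
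\kappa|n|\,\partial_\zeta\theta&=\fm c_v(\theta-\theta^-)+p^-(u_\nu-u_\nu^-)-\tfrac12\fm|u-u^-|^2,
\end{align*}
where the last one is absent in the isentropic case. A bounded solution has $u_\tau\equiv u_\tau^-$. It is classical that, across a compressive shock, $u_\nu^-$ is supersonic and $u_\nu^+$ is subsonic \cite{CF}.

In the isentropic case, the right side of the second equation is a strictly convex function of $u_\nu$ with zeros $u_\nu^+<u_\nu^-$. Its derivative is positive at $u_\nu^-$ and negative at $u_\nu^+$, and there is one connecting orbit. For the full system we use Gilbarg's theorem \cite{G}: for an ideal gas with positive state-dependent coefficients $2\mu+\lambda$ and $\kappa$, every compressive shock has a profile, which is unique up to translation. At either end state, the Jacobian of the last two right sides with respect to $(u_\nu,\theta)$ is
\[
\begin{pmatrix}\fm-p/u_\nu&\rho\\ p&\fm c_v\end{pmatrix},\qquad\text{with determinant }\ \fm^2c_v\Big(1-\frac{(1+1/c_v)\theta}{u_\nu^2}\Big).
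\]
At the supersonic state the determinant and the diagonal entries are positive. At the subsonic state the determinant is negative. These signs persist when the rows are divided by positive numbers.

The directions $u_\tau$ are unstable at both ends. So in both systems $U_0^-$ is a repeller, and $U_0^+$ is hyperbolic with a one-dimensional stable manifold. Transversality is then automatic, and the orbit depends continuously on $y$. Two local continuous parametrizations of it differ by a continuous translation in $\zeta$, so a partition of unity gives a global one.
\end{proof}

For the rest of this subsection we consider \eqref{GS} under (S) and (P), and we take $h=\eps$ and $\xi=x_1-\psi(y)$. In the coordinates $(y,\xi)$,
\begin{equation}\label{int}
\mathcal N(U)=\partial_\xi\big(\mathcal P(U)+\mathcal Q(U)\big),
\end{equation}
where
\begin{align*}
\mathcal P(U)&=F(y,U)-F^*(y)-B(y,U)\,\eps\partial_\xi w,\\
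\mathcal Q(U)&=-\eps\sum_{j\ge1,\,k\ge2}n_jB_{jk}(U)\partial_kw+\int_0^\xi\Big(\partial_tf_0(U)+\sum_{j\ge2}\partial_jG_j(U)\Big)d\xi,\\
G_j(U)&=f_j(U)-\sum_{k\ge1}n_kB_{jk}(U)\,\eps\partial_\xi w-\eps\sum_{k\ge2}B_{jk}(U)\partial_kw .
\end{align*}
The profile solves $\mathcal P(\bar U)=0$. Let $\mathcal L$ be the linearization of $\mathcal P$ at $\bar U$. It is an ordinary differential operator in $\zeta$ with parameter $y$, and it differentiates only $v^{II}$.

\begin{lemma}\label{lem24}
After a $y$-dependent translation of the profiles, the following hold for some $c_*>0$ and some real-analytic function $\mathbf e:Y\to\bbr^{q_2}$.

{\rm(1)} For $y\in Y$, the map $v\mapsto(\mathcal Lv,\mathbf e\cdot v^{II}(0))$ is an isomorphism from $L^\infty\times W^{1,\infty}$ onto $L^\infty\times\bbr$. The same is true in the spaces weighted by any $\omega(\zeta)>0$ with $|\partial_\zeta\ln\omega|\le c_*$, and
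\begin{equation}\label{ode}
\sup_\zeta\frac{|v|+|\partial_\zeta v^{II}|}{\omega}\le C\sup_\zeta\frac{|\mathcal Lv|}\omega+C\,\frac{|\mathbf e\cdot v^{II}(0)|}{\omega(0)} .
\end{equation}

{\rm(2)} $\bar U$ extends holomorphically in $y$ to a complex neighborhood of $Y$. There $|\partial_\zeta^k(\bar U-U_0^\pm)|\le C_ke^{-c_*|\zeta|}$ for $\pm\zeta\ge0$ and all $k$.
\end{lemma}

\begin{proof}
The vector $\partial_\zeta\bar w(y,0)$ is continuous and nonzero. Choose real-analytic $\mathbf e(y)$ and $w_*(y)$ uniformly close to $\partial_\zeta\bar w(y,0)$ and $\bar w(y,0)$. After a small continuous translation we have
\[
\mathbf e\cdot(\bar w(y,0)-w_*)=0,\qquad\mathbf e\cdot\partial_\zeta\bar w(y,0)>0 .
\]
The first $q_1$ equations of $\mathcal Lv=g$ determine $v^I$ algebraically. The remaining ones form the variational equation of the reduced profile equation, with a bounded source. This equation has exponential dichotomies on both half-lines; see \cite{P}. So it has a bounded solution on each half-line. By (P), the values at $\zeta=0$ of the homogeneous solutions bounded on one half-line or the other span $\bbr^{q_2}$. The two solutions can therefore be matched, and $\mathcal L$ is onto. By the dimension count in (P), its kernel is spanned by $\partial_\zeta\bar U$. This gives the isomorphism, and its inverse is uniformly bounded because $Y$ is compact. Conjugation by $\omega$ changes $\mathcal L$ by an operator of norm at most $Cc_*$, and (1) follows.

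For (2), consider the map
\[
(y,v)\mapsto\big(\mathcal P(U),\ \mathbf e\cdot(w(0)-w_*)\big),\qquad U=\vartheta_-U_0^-+\vartheta_+U_0^++v .
\]
Since $F(y,U_0^\pm)=F^*(y)$ also for complex $y$, this map is analytic in the spaces with weight $e^{-c_*|\zeta|}$. For small $c_*$, each profile gives a zero in this space, because the end states are hyperbolic. By (1) and the analytic implicit function theorem, a holomorphic branch of zeros passes through each profile. By local uniqueness in the unweighted space, this branch is $\bar U(y,\cdot)$ for nearby $y\in Y$. The bounds for higher derivatives in $\zeta$ follow from \eqref{prof}.
\end{proof}

Put $\tn v_m=\|v\|_m+\|\partial_\zeta v^{II}\|_m$. For smooth $g$ on $\Pi$, let $\mathcal Gg$ be the restriction to $\Pi$ of the bounded solution of
\begin{equation}\label{Gdef}
\mathcal Lv=\chi(\xi/\xi_0)\,g\quad(\xi\in\bbr),\qquad\mathbf e\cdot v^{II}|_{\xi=0}=0 .
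\end{equation}

\begin{lemma}\label{lem25}
If $R$ is large and $2\eps RL^2(m+1)\le c_*$, then $\tn{\mathcal Gg}_m\le C\|g\|_m$.
\end{lemma}

\begin{proof}
Extend the weights to $\xi\in\bbr$ by replacing $|\xi|$ with $\min(|\xi|,\xi_0)$. By \eqref{phi}, $|\partial_\zeta\ln\omega_\alpha|\le c_*$ for $|\alpha|\le m$. The right side of \eqref{Gdef} has compact support in $\zeta$. By Lemma \ref{lem24}, $v$ is therefore smooth and decays exponentially with all its derivatives. Hence
\[
X:=\max_{|\alpha|\le m}\ \sup_{t\le T_1,\ \xi\in\bbr}\frac{|Z^\alpha v|+|\partial_\zeta Z^\alpha v^{II}|}{\omega_\alpha}<\infty .
\]
Since $\partial_\zeta=(\sech z)Z_1$,
\[
Z^\alpha\partial_\zeta v^{II}-\partial_\zeta Z^\alpha v^{II}=\sum_{i=1}^{\alpha_1}\binom{\alpha_1}i\frac{\partial_z^i\sech z}{\sech z}\,\partial_\zeta Z^{\alpha-ie_1}v^{II}.
\]
The coefficients are bounded because $\alpha_1\le s+2$, and $\omega_{\alpha-ie_1}\le(4/R)^i\omega_\alpha$. So this commutator is at most $CR^{-1}X\omega_\alpha$. In particular $\tn v_m\le CX$.

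The coefficients of $\mathcal L$ are $\cO(1)$ on the whole line, by Lemma \ref{lem24}\,(2). The second bound in \eqref{base} and the Leibniz estimate in the proof of Lemma \ref{lem21} then give
\[
|\mathcal LZ^\alpha v-Z^\alpha\mathcal Lv|\le CR^{-1}X\omega_\alpha .
\]
At $\xi=0$ we also have $|\mathbf e\cdot Z^\alpha v^{II}|\le CR^{-1}X\omega_\alpha$. For $\alpha_1=0$ this follows in the same way, by differentiating the condition in \eqref{Gdef}. For $\alpha_1\ge1$ it holds because $Z^\alpha v^{II}=\partial_\zeta Z^{\alpha-e_1}v^{II}$ at $\xi=0$.

Finally, $\|\chi(\xi/\xi_0)\|_m\le C$, since $\alpha_1\le s+2$ and $h\le\xi_0$. Applying \eqref{ode} to $Z^\alpha v$ with $\omega=\omega_\alpha$, we obtain $X\le C\|g\|_m+CR^{-1}X$. The lemma follows for large $R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop21} under {\rm(P)}]
We start from
\[
U^0=\bar U(y,\zeta)+\sum_\pm\vartheta_\pm(\zeta)\big(U^\pm(y,\xi)-U^\pm_0(y)\big).
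\]
By Lemma \ref{lem24}\,(2) and Cauchy's inequalities in $y$,
\begin{equation}\label{U0}
\tn{U^0-\bar U}_m\le C\xi_0,\qquad U^0-U^\pm=\cO(e^{-c|\zeta|})\quad\text{for }\pm\xi\ge0 .
\end{equation}

\emph{Step 1. The first error.} We claim that
\begin{equation}\label{defect}
(\mathcal P+\mathcal Q)(U^0)=\cO(\eps).
\end{equation}
Consider $\xi\ge0$; the other side is the same. The inviscid equations for $U^+$ read
\[
F(y,U^+)-F^*+\int_0^\xi\Big(\partial_tf_0(U^+)+\sum_{j\ge2}\partial_jf_j(U^+)\Big)d\xi=0 .
\]
Subtracting this identity, we find
\begin{align*}
(\mathcal P+\mathcal Q)(U^0)={}&H(y,\xi,\xi/\eps)+\cO(\eps)\\
&+\int_0^\xi\Big(\partial_t\big(f_0(U^0)-f_0(U^+)\big)+\sum_{j\ge2}\partial_j\big(G_j(U^0)-f_j(U^+)\big)\Big)d\xi .
\end{align*}
Here $H=F(y,U^0)-B(y,U^0)\partial_\zeta w^0-F(y,U^+)$, computed with $\xi$ and $\zeta$ as independent variables. The function $H$ is holomorphic in $y$ and decays exponentially as $\zeta\to+\infty$, with all its derivatives. By \eqref{prof} it vanishes at $\xi=0$, so it contains the factor $\xi=\eps\zeta$. Hence $H(y,\xi,\xi/\eps)=\cO(\eps)$. The integrand is $\cO(e^{-c\zeta}+\eps)$, and \eqref{intO} proves \eqref{defect}.

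\emph{Step 2. The iteration.} Define
\[
\mathcal Tv=\mathcal G\big(\mathcal Lv-\mathcal P(U^0+v)-\mathcal Q(U^0+v)\big).
\]
Let $\tn v_m,\tn{\tilde v}_m\le\eta$, and let $\eta$, $\xi_0$ and $\eps RL^2(m+1)$ be small. The expression $\mathcal P(U)$ is an analytic function of $(y,U,\partial_\zeta w)$. Lemma \ref{lem21}\,(4) with $\bar f=(y,\bar U,\partial_\zeta\bar w)$, together with \eqref{U0}, gives
\[
\|\mathcal L(v-\tilde v)-\mathcal P(U^0+v)+\mathcal P(U^0+\tilde v)\|_m\le C(\eta+\xi_0)\tn{v-\tilde v}_m .
\]
By Lemma \ref{lem21}\,(2), the operator $\eps\partial_k$, $k\ge2$, has norm at most $2\eps Rm$ from $\|\cdot\|_m$ to $\|\cdot\|_{m-1}$. So the first term of $\mathcal Q$ has Lipschitz constant $C\eps Rm$ from $\tn\cdot_m$ to $\|\cdot\|_{m-1}$, and $f_0$ and $G_j$ have Lipschitz constant $C$. By Lemma \ref{lem21}\,(2) and (3), the operators $\int_0^\xi\partial_t$ and $\int_0^\xi\partial_j$ have norm at most $C/L$ from $\|\cdot\|_{m-1}$ to $\|\cdot\|_{m-2}$. With Lemma \ref{lem25} we obtain
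\[
\tn{\mathcal Tv-\mathcal T\tilde v}_{m-2}\le C\big(\eta+\xi_0+L^{-1}+\eps Rm\big)\tn{v-\tilde v}_m .
\]
Also $\tn{\mathcal T0}_m\le C\eps$, by \eqref{defect} and \eqref{base}.

Now fix $R$ large, then $\eta$ small and $L$ large. Put $N=\lfloor c/\eps\rfloor$, where $c$ is small depending on $R$ and $L$. For small $\eps$, Lemma \ref{lem22} applies and gives a smooth $v$ with
\[
\tn v_{s+2}\le C\eps,\qquad\tn{\mathcal Tv-v}_{s+2}\le Ce^{-c/\eps}.
\]

\emph{Step 3. Conclusion.} Put $U^{\rm loc}=U^0+v$ and $\ell_1=\xi_0/2$. For $|\xi|\le\ell_1$ we have $\mathcal L\mathcal Gg=g$, and therefore
\[
(\mathcal P+\mathcal Q)(U^{\rm loc})=\mathcal L(v-\mathcal Tv).
\]
Each derivative in $(t,x)$ is a combination of the $Z_j$ and costs at most a factor $C\jx^{-1}\le C/\eps$. Hence \eqref{int} gives \eqref{loc1}, and \eqref{U0} gives \eqref{loc2}.
\end{proof}

\subsection{Contact Layer}

Now let the front be a contact discontinuity, and let $h^3=\eps$. We treat the full system, with entropy $S=c_v\ln\theta-\ln\rho$. For the isentropic system one omits $S$. The momentum and energy equations can be written as
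\begin{gather*}
(\partial_t+u\cdot\nabla)u+\frac{\nabla p}\rho=\eps\mathfrak f,\qquad(\partial_t+u\cdot\nabla)S=\eps\mathfrak g,\\
\mathfrak f=\frac{\div\bbs}\rho,\qquad\mathfrak g=\frac{\div(\kappa\nabla\theta)+\bbs:\nabla u}{\rho\theta}.
\end{gather*}
We use coordinates $x_1=\Phi(y,\xi)$ whose level surfaces move with the fluid:
\begin{equation}\label{eik}
\Phi_t+u'\cdot\nabla'\Phi=u_1,\qquad J:=\partial_\xi\Phi>0 .
\end{equation}
In these coordinates the material derivative is $D=\partial_t+u'\cdot\nabla'$. Put
\begin{gather*}
P=(P_0,P')=(\Phi_t,\nabla'\Phi),\qquad M=\rho J,\qquad\tau=u'+u_1P',\\
a=(M,\tau,S),\qquad b=(p,P),\qquad V=(a,b).
\end{gather*}
On the set $\{M>0,\ p>0\}$, both $U$ and $J$ are analytic functions of $V$:
\begin{equation}\label{UV}
\rho=\rho(p,S),\qquad J=\frac M\rho,\qquad u_1=\frac{P_0+\tau\cdot P'}{1+|P'|^2},\qquad u'=\tau-u_1P' .
\end{equation}
The derivatives $\partial_{x_1}$ and $\partial_{x_j}$ become $J^{-1}\partial_\xi$ and $\partial_j-P_jJ^{-1}\partial_\xi$. Adding $P'$ times the first momentum equation to the others removes $\partial_\xi p$ from them. Moreover $DP'=\nabla'P_0+u'\cdot\nabla'P'$. The Navier-Stokes equations thus take the form
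\begin{equation}\label{gour}
\begin{cases}
\partial_tM=-\nabla'\cdot(Mu'),\\
\partial_t\tau=-u'\cdot\nabla'\tau-\rho^{-1}\nabla'p+u_1(\nabla'P_0+u'\cdot\nabla'P')+\eps(\mathfrak f'+\mathfrak f_1P'),\\
\partial_tS=-u'\cdot\nabla'S+\eps\mathfrak g,\\
\partial_\xi p=-M\,Du_1+\eps M\mathfrak f_1,\\
\partial_\xi P=\nabla_yJ .
\end{cases}
\end{equation}
When $P=\nabla_y\Phi$ and $J=\partial_\xi\Phi$, the first four lines are equivalent to the Navier-Stokes equations. We abbreviate \eqref{gour} as
\[
\partial_ta=\mathcal A(V),\qquad\partial_\xi b=\mathcal B(V),
\]
and write $\mathcal A_0,\mathcal B_0$ for the right sides with $\eps=0$. The key fact is that $\mathcal A_0$ and $\mathcal B_0$ contain no derivative in $\xi$. The first is linear in $\nabla'V$ and the second is linear in $\nabla_yV$, with coefficients analytic in $V$.

To describe the viscous terms, note that each $h\partial_{x_j}$ is a combination of $Z_1,\dots,Z_d$ with coefficients analytic in $(V,\sech z,h)$. Since $\eps=h^3$, every viscous term in \eqref{gour} is a sum of terms
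\begin{equation}\label{form}
g_1\,Z_jg_2,\qquad1\le j\le d,
\end{equation}
where $g_1,g_2$ are analytic functions of $(V,hZ_1V,\dots,hZ_dV,\sech z,h)$ and one of them is linear in $(hZ_1V,\dots,hZ_dV)$.

\begin{proof}[Proof of Proposition \ref{prop21} for a contact discontinuity]
\emph{Step 1. The first approximation.} Solve \eqref{eik} with the velocity $u^\pm(t,\Phi,x')$ and the initial value $\psi(0,x')+\xi$. For small $t$ and $|\xi|$ this gives analytic functions $\Phi^\pm$, and hence analytic solutions $V^\pm=(a^\pm,b^\pm)$ of \eqref{gour} with $\eps=0$. Since $u^\pm\cdot n=\psi_t$ on the front, uniqueness gives $\Phi^\pm|_{\xi=0}=\psi$. As $[p]=0$, it follows that
\[
b^+=b^-=(p^\pm,\nabla_y\psi)\qquad\text{at }\xi=0 .
\]
For $\vartheta\in[0,1]$, put $b^\vartheta=\vartheta b^++(1-\vartheta)b^-$, and let $a^\vartheta$ solve
\[
\partial_ta^\vartheta=\mathcal A_0(a^\vartheta,b^\vartheta),\qquad a^\vartheta=\vartheta a^++(1-\vartheta)a^-\quad\text{at }t=0 .
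\]
Here $\xi$ and $\vartheta$ are only parameters. By the Cauchy-Kovalevskaya theorem, $a^\vartheta$ exists for small $t$ and $|\xi|$, is analytic in $(y,\xi,\vartheta)$, and has $M>0$. By uniqueness it equals $a^+$ for $\vartheta=1$ and $a^-$ for $\vartheta=0$.

Let $\bar V=(\bar a,\bar b)$ be $(a^\vartheta,b^\vartheta)$ evaluated at $\vartheta=\vartheta_+(\zeta)$. For complex $z'$ with $|z'|\le r$ and $r$ small, we have $|h\sinh(z+z')-\xi|\le Cr\jx$. Also $\vartheta_+(\sinh(z+z'))$ stays close to $[0,1]$, and it is within $Ce^{-c|\zeta|}$ of $1$ for $\zeta\ge0$ and of $0$ for $\zeta\le0$. Cauchy's inequalities give
\begin{equation}\label{V0}
\bar V=\cO(1),\qquad\bar V-V^\pm=\cO(e^{-c|\zeta|})\quad\text{for }\pm\xi\ge0 .
\end{equation}

\emph{Step 2. The iteration.} Define
\[
\mathcal Tv=\Big(\bar a|_{t=0}+\int_0^t\mathcal A(\bar V+v)\,dt,\ \ \bar b|_{\xi=0}+\int_0^\xi\mathcal B(\bar V+v)\,d\xi\Big)-\bar V .
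\]
We claim that $\mathcal T0=\cO(h)$. By \eqref{form}, the viscous terms at $\bar V$ are $\cO(h)$. The inviscid part of the first component vanishes by the choice of $a^\vartheta$. For $\pm\xi\ge0$, the inviscid part of the second component is
\[
b^\pm-\bar b+\int_0^\xi\big(\mathcal B_0(\bar V)-\mathcal B_0(V^\pm)\big)d\xi .
\]
Here $b^\pm-\bar b=\pm\vartheta_\mp(\zeta)(b^+-b^-)=\cO(h)$, because $b^+-b^-$ contains the factor $\xi=h\zeta$. The integral is $\cO(h)$ by \eqref{V0} and \eqref{intO}. This proves the claim.

Let $\|v\|_m,\|\tilde v\|_m\le\eta$, with $\eta$ and $hRm$ small. By Lemma \ref{lem21}\,(2), $\|hZ_k(\bar V+v)\|_{m-1}\le ChRm$ for $k\ge1$. By Lemma \ref{lem21}\,(4), the functions $g_1,g_2$ in \eqref{form} are then bounded and Lipschitz from $\|\cdot\|_m$ to $\|\cdot\|_{m-1}$. The same is true of the coefficients of $\mathcal A_0$ and $\mathcal B_0$. Time derivatives occur only in $\mathcal B_0$, so Lemma \ref{lem21}\,(1) and (2) give
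\begin{align*}
\|\mathcal A(\bar V+v)-\mathcal A(\bar V+\tilde v)\|'_{m-2}&\le C\|v-\tilde v\|_m,\\
\|\mathcal B(\bar V+v)-\mathcal B(\bar V+\tilde v)\|'_{m-2}&\le CL\|v-\tilde v\|_m .
\end{align*}
By Lemma \ref{lem21}\,(3), $\|\mathcal Tv-\mathcal T\tilde v\|_{m-2}\le CL^{-1}\|v-\tilde v\|_m$. Fix $R$ large, $\eta$ small and $L$ large, and take $N=\lfloor c/h\rfloor$ with $c$ small. Lemma \ref{lem22} gives a smooth $v$ with
\[
\|v\|_{s+4}\le Ch,\qquad\|\mathcal Tv-v\|_{s+4}\le Ce^{-c/h}.
\]

\emph{Step 3. Return to the original variables.} Put $V=\bar V+v$. Using \eqref{UV}, define
\[
\Phi=\psi+\int_0^\xi J(V)\,d\xi,\qquad U^{\rm loc}(t,\Phi(y,\xi),x')=U(V(y,\xi)).
\]
Since $c\le J\le C$, this defines $U^{\rm loc}$ for $\delta\le\ell_1:=c\xi_0$. Moreover $x_1-\psi$ has the sign of $\xi$ and is comparable to it. The derivatives in $(t,x)$ are combinations of the fields $\jx^{-1}Z_j$, with coefficients whose $Z$-derivatives up to order $s+3$ are bounded.

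Differentiating $\mathcal Tv-v$, we see that $V$ solves \eqref{gour} up to an error of size $e^{-c/h}$ in $C^s$. The last component of $\mathcal Tv-v$ is $\nabla_y\Phi-P$, which is therefore of size $e^{-c/h}$ in $C^{s+2}$. We now reverse the computation that led to \eqref{gour}. Every term of $\mathcal N(U^{\rm loc})$ that does not cancel contains one of these errors or a derivative of it, and its other factors are bounded by fixed powers of $1/h$. This proves \eqref{loc1}.

Finally, let $\pm\xi\ge0$. By \eqref{V0} and \eqref{intO}, the function $\Phi-\Phi^\pm=\int_0^\xi(J(V)-J(V^\pm))\,d\xi$ and its $Z$-derivatives up to order $s+2$ are bounded by $Ch$. Write
\[
(U^{\rm loc}-U^e)\circ\Phi=\big(U(V)-U(V^\pm)\big)+\big(U^\pm\circ\Phi^\pm-U^\pm\circ\Phi\big).
\]
The same derivatives of the right side are bounded by $C(h+e^{-c|\zeta|})$, and \eqref{loc2} follows.
\end{proof}

\subsection{Approximate Solution Profile}

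Assume the hypotheses of Theorem \ref{thm1}\,(1) or of Theorem \ref{thm2}. By Lemma \ref{lem23}, Proposition \ref{prop21} applies to every front, and we may take the same $T_1$ and $\ell_1$ for all of them. Fix $\ell\in(0,\ell_1/2]$ such that $\psi_{i+1}-\psi_i\ge4\ell$, and set
\[
\tilde U=U^e+\sum_i\chi\Big(\frac{\delta_i}{2\ell}\Big)\big(U_i^{\rm loc}-U^e\big),\qquad\mathcal R=f_0'(\tilde U)^{-1}\mathcal N(\tilde U).
\]
Then $\tilde U=U_i^{\rm loc}$ for $\delta_i\le\ell$, so $\tilde U$ is smooth on $[0,T_1]\times\Omega$. For small $\eps$ it takes values in a fixed compact subset of the state space. Let
\[
\Lambda=1/h_i\quad\text{where }\delta_i\le\ell/2,\qquad\Lambda=1\quad\text{elsewhere},
\]
so that $1\le\Lambda\le1/\eps$. For some $c_0>0$ we have
\begin{gather}
|\partial^\alpha_{t,x}\tilde U|\le C\Lambda^{|\alpha|}\quad(|\alpha|\le s+2),\qquad\sup_{t\le T_1}\|\mathcal R\|_{H^s}\le Ch_*,\label{app1}\\
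|\partial^\alpha\mathcal R|\le Ce^{-c_0/h_i}\qquad(\delta_i\le\ell,\ |\alpha|\le s).\label{app2}
\end{gather}
Indeed, the first bound follows from \eqref{loc2}, and \eqref{app2} follows from \eqref{loc1}. Where all $\delta_i\ge\ell$, the difference $\tilde U-U^e$ has bounded support and is $O(h_*)$ in $C^{s+2}$, while $\mathcal N(U^e)$ is $O(\eps)$ in $H^s$. This gives the bound on $\|\mathcal R\|_{H^s}$. By \eqref{loc2}, the estimates \eqref{rate} hold with $\tilde U$ in place of $U^\eps$.

\section{Reformulation of the Problem}

We look for the exact solution in the form $U=\tilde U+v$. By \eqref{SF}, the perturbation satisfies
\begin{equation}\label{REF}
\partial_tv+\sum_jA_j(U)\partial_jv-\eps\Big(0,\sum_{j,l}C_{jl}(U)\partial_j\partial_lv^{II}\Big)=-\mathcal R+\mathcal F_1+\eps(0,\mathcal F_2),
\end{equation}
where
\begin{align*}
\mathcal F_1&=-\sum_j\big(A_j(U)-A_j(\tilde U)\big)\partial_j\tilde U,\\
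\mathcal F_2&=\sum_{j,l}\big(C_{jl}(U)-C_{jl}(\tilde U)\big)\partial_j\partial_l\tilde w+Q(U)(\nabla U,\nabla U)-Q(\tilde U)(\nabla\tilde U,\nabla\tilde U).
\end{align*}
From now on $\partial^\alpha$ denotes spatial derivatives. Let $c_1=\min(1,c_0/\ell)$. For a large constant $K$, put
\[
\Theta_i=\exp\frac{c_1(\ell-\delta_i)-Kt}{h_i},\qquad W_k=1+\sum_ih_i^{2k}\Theta_i,\qquad T=\min\Big(T_1,\frac{c_1\ell}{4K}\Big).
\]
For $t\le T$, the weights $W_k$ are exponentially large in the layers, and they are bounded where all $\delta_i\ge\ell$. We measure $v$ by
\[
\mathcal E(t)=\sum_{|\alpha|\le s}\int_\Omega W_{|\alpha|}|\partial^\alpha v|^2dx\ \ge\ \|v(t)\|_{H^s}^2 .
\]

\begin{proposition}\label{prop31}
There are $K,C,\eps_0>0$ with the following property. If $\eps<\eps_0$, $v(0)\in H^\infty(\Omega)$ and $\mathcal E(0)\le h_*^2$, then \eqref{REF} has a unique solution $v\in C^\infty([0,T];H^\infty(\Omega))$ with this initial value, and $\mathcal E(t)\le Ch_*^2$ on $[0,T]$.
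\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Take $v(0)=0$ in Proposition \ref{prop31}, and put $U^\eps=\tilde U+v$. Then $\|v\|_{L^2}+\|v\|_{L^\infty}\le Ch_*$ on $[0,T]$. Since $\tilde U$ satisfies \eqref{rate}, so does $U^\eps$. This proves Theorem \ref{thm1}\,(1) and Theorem \ref{thm2}.

For Theorem \ref{thm1}\,(2) we use the usual entropy argument. Let $\mathfrak h$ be the mechanical energy density in the isentropic case and $-\rho S$ in the full case, and let $\mathfrak q$ be its inviscid flux. Smooth solutions satisfy
\[
\partial_t\mathfrak h+\div\mathfrak q=\eps\div\mathfrak j-\eps\mathfrak d,
\]
where, respectively,
\[
(\mathfrak j,\mathfrak d)=(\bbs u,\ \bbs:\nabla u),\qquad(\mathfrak j,\mathfrak d)=\Big(-\frac{\kappa\nabla\theta}\theta,\ \frac{\bbs:\nabla u}\theta+\frac{\kappa|\nabla\theta|^2}{\theta^2}\Big).
\]
By \eqref{VIS}, $|\mathfrak j|^2\le C\mathfrak d$ on compact sets of states. If we test with $\phi^2$, where $\phi\in C_c^\infty((0,T)\times\Omega)$, the right side is therefore at most $C\eps\iint|\nabla\phi|^2$. In the limit, the measure $\partial_t\mathfrak h(U^e)+\div\mathfrak q(U^e)$ is nonpositive. On a shock this is equivalent to $\fm(\rho^+-\rho^-)>0$; see \cite{CF}. This quantity does not vanish on the front, so it is positive on the whole front.
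\end{proof}

For fixed $\eps$, the system \eqref{REF} is symmetric hyperbolic in $v^I$ and strongly parabolic in $v^{II}$. The classical local theory \cite{VH,K} gives a unique smooth solution. This solution continues as long as its $H^s$ norm stays bounded and $U$ stays in a compact subset of the state space. Fix $\eta_1\in(0,1]$, independent of $\eps$, such that $\|v\|_{H^s}\le\eta_1$ keeps $\tilde U+v$ in a small compact neighborhood of the range of $\tilde U$ in the state space. Since $h_*\to0$, Proposition \ref{prop31} follows by a continuity argument from the next result.

\begin{proposition}[a priori estimates]\label{prop32}
There are $K,C,\eps_1>0$ with the following property. Let $\eps<\eps_1$ and $t_1\le T$, and let $v\in C^\infty([0,t_1];H^\infty)$ solve \eqref{REF} with
\begin{equation}\label{PA}
\sup_{0\le t\le t_1}\|v(t)\|_{H^s}\le\eta_1 .
\end{equation}
Then $\mathcal E(t)\le C(\mathcal E(0)+h_*^2)$ for $0\le t\le t_1$.
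\end{proposition}

\section{A Priori Estimates}

We assume \eqref{PA} and $t\le t_1\le T$. Until $K$ is fixed at the end, all constants are independent of $K$ as well as of $\eps$. Put
\[
H_k=\sum_ih_i^{2k-1}\Theta_i,\qquad\mathcal H(t)=\sum_{|\alpha|\le s}\int_\Omega H_{|\alpha|}|\partial^\alpha v|^2dx,\qquad
|v|_{k,\Lambda}=\sum_{|\beta|\le k}\Lambda^{k-|\beta|}|\partial^\beta v| .
\]

\begin{lemma}\label{lem41}
For small $\eps$ and $|\alpha|=k\le s$,
\begin{gather}
\partial_tW_k\le-(K-C)H_k,\qquad|\nabla W_k|\le CH_k,\qquad\eps H_k\le W_k\qquad\text{a.e.},\label{w1}\\
\int_\Omega(\Lambda W_k+H_k)|v|_{k,\Lambda}^2\,dx\le C(\mathcal E+\mathcal H),\label{w2}\\
\int_\Omega W_k|\partial^\alpha\mathcal R|^2dx\le Ch_*^2.\label{w3}
\end{gather}
\end{lemma}

\begin{proof}
The bounds \eqref{w1} hold because $\delta_i$ is Lipschitz and $\eps\le h_i$.

For \eqref{w2} it suffices to show that
\[
(\Lambda W_k+H_k)\Lambda^{2(k-j)}\le C(W_j+H_j),\qquad0\le j\le k .
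\]
Where $\Lambda=1$ this is clear, since $W_k$ and $H_k$ decrease with $k$. Where $\delta_i\le\ell/2$, the choice of $T$ gives $\Theta_i\ge e^{c_1\ell/(4h_i)}\ge h_i^{-2s}$. For every other front we have $\delta_l\ge3\ell$ there, so $h_l^{-1}\Theta_l\le C$. Hence $W_k\le Ch_i^{2k}\Theta_i$ and $H_k\le Ch_i^{2k-1}\Theta_i$. The left side is then at most $Ch_i^{2j-1}\Theta_i\le CH_j$.

Where $\delta_i\le\ell$ we have $W_k\le Ce^{c_0/h_i}$, so $W_k|\partial^\alpha\mathcal R|^2\le Ce^{-c_0/h_i}$ by \eqref{app2}. Elsewhere $W_k\le C$, and \eqref{app1} applies. This proves \eqref{w3}.
\end{proof}

\begin{lemma}\label{lem42}
Let $|\alpha|=k\le s$ and $v_\alpha=\partial^\alpha v$. With all matrices evaluated at $U$,
\begin{equation}\label{diff}
\begin{aligned}
A_0\partial_tv_\alpha+\sum_jA_0A_j\partial_jv_\alpha&-\eps\Big(0,\sum_{j,l}\partial_j\big(A_0^{II}C_{jl}\partial_lv_\alpha^{II}\big)\Big)\\
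&=-A_0\partial^\alpha\mathcal R+G_\alpha+\eps\Big(0,\sum_j\partial_jG_{\alpha,j}\Big),
\end{aligned}
\end{equation}
where $|G_\alpha|+|G_{\alpha,j}|\le C\Lambda|v|_{k,\Lambda}$. Moreover $|\partial_tU|+|\nabla U|\le C\Lambda$.
\end{lemma}

\begin{proof}
Since $s>d+2$, the assumption \eqref{PA} and Sobolev's inequality give
\begin{equation}\label{sob}
|\partial^\beta v|\le C\qquad\text{for }|\beta|\le(s+2)/2 .
\end{equation}
By \eqref{app1}, $|\nabla U|\le C\Lambda$ and $|\nabla^2U|\le C\Lambda^2$. The equation and $\eps\Lambda\le1$ then give $|\partial_tU|\le C\Lambda$.

Apply $A_0\partial^\alpha$ to \eqref{REF}, and separate the left side of \eqref{diff} and the term with $\mathcal R$. Each remaining term is a product of a smooth function of $(\tilde U,v)$, of derivatives of $\tilde U$, and of at least one factor $\partial^\beta v$ with $|\beta|\ge0$. There are two kinds of terms. Those without $\eps$ contain $k+1$ derivatives in total, and at most $k$ on any one factor $v$. Those with $\eps$ contain $k+2$ derivatives in total, and at most $k+1$ on any one factor $v$. The latter occur only in the components $II$.

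Suppose first that the highest derivative of $v$ in a term is $\partial^\beta v$ with $|\beta|\le k$. All other factors $v$ are covered by \eqref{sob}. By \eqref{app1} the term is bounded by $C\Lambda^{k+1-|\beta|}|\partial^\beta v|$ or by $C\eps\Lambda^{k+2-|\beta|}|\partial^\beta v|$. Both are at most $C\Lambda|v|_{k,\Lambda}$, and we put the term in $G_\alpha$.

Any other term has the form $\eps g\,\partial_j\partial^\beta v$ with $|\beta|=k$, where $g$ is a smooth function of $(\tilde U,v)$ times one first derivative of $\tilde U$ or $v$. Thus $|g|\le C\Lambda$ and $|\nabla g|\le C\Lambda^2$. Write it as $\eps\partial_j(g\,\partial^\beta v)-\eps(\partial_jg)\partial^\beta v$. We put $g\,\partial^\beta v$ in $G_{\alpha,j}$ and the second term in $G_\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop32}]
Multiply \eqref{diff} by $2W_kv_\alpha$ and integrate over $\Omega$. By the symmetry in (S),
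\[
\frac d{dt}\int W_k\,v_\alpha\cdot A_0v_\alpha+2\eps\int W_k\sum_{j,l}\partial_jv^{II}_\alpha\cdot A_0^{II}C_{jl}\partial_lv_\alpha^{II}=I_1+I_2+I_3+I_4,
\]
where
\begin{align*}
I_1&=\int v_\alpha\cdot\Big(\partial_tW_k\,A_0+\sum_j\partial_jW_k\,A_0A_j\Big)v_\alpha,\\
I_2&=\int W_k\,v_\alpha\cdot\Big(\big(\partial_tA_0+\sum_j\partial_j(A_0A_j)\big)v_\alpha+2G_\alpha\Big),\\
I_3&=-2\int W_k\,v_\alpha\cdot A_0\partial^\alpha\mathcal R,\\
I_4&=-2\eps\sum_j\int\Big(\partial_jW_k\,v_\alpha^{II}\cdot\big(\sum_lA_0^{II}C_{jl}\partial_lv_\alpha^{II}+G_{\alpha,j}\big)+W_k\,\partial_jv_\alpha^{II}\cdot G_{\alpha,j}\Big).
\end{align*}
By (S), the second term on the left is at least $c_2\eps\int W_k|\nabla v_\alpha^{II}|^2$ for some $c_2>0$. For large $K$, Lemmas \ref{lem41} and \ref{lem42} give
\[
I_1\le-(cK-C)\int H_k|v_\alpha|^2,\qquad I_2\le C\int\Lambda W_k|v|_{k,\Lambda}^2\le C(\mathcal E+\mathcal H),\qquad I_3\le C(\mathcal E+h_*^2).
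\]
For $I_4$ we use Young's inequality together with $\eps H_k\le W_k$ and $\eps\Lambda\le1$:
\begin{align*}
I_4&\le C\eps\int(H_k+\Lambda W_k)|v|_{k,\Lambda}|\nabla v_\alpha^{II}|+C\eps\int\Lambda H_k|v|_{k,\Lambda}^2\\
&\le c_2\eps\int W_k|\nabla v_\alpha^{II}|^2+C\int(H_k+\Lambda W_k)|v|_{k,\Lambda}^2 .
\end{align*}
The first term is absorbed by the dissipation, and the second is bounded by \eqref{w2}.

Let $\tilde{\mathcal E}=\sum_{|\alpha|\le s}\int W_{|\alpha|}v_\alpha\cdot A_0v_\alpha$, which is comparable to $\mathcal E$. Summing over $\alpha$, we obtain
\[
\frac{d\tilde{\mathcal E}}{dt}+(cK-C)\mathcal H\le C(\tilde{\mathcal E}+h_*^2),
\]
with $c$ and $C$ independent of $K$ and $\eps$. We now fix $K$ so large that $cK\ge C$. This also fixes $T>0$, independently of $\eps$. Gronwall's inequality gives $\mathcal E(t)\le C(\mathcal E(0)+h_*^2)$. This proves Proposition \ref{prop32}, and with it Theorems \ref{thm1} and \ref{thm2}.
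\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} D. Benedetto and M. Pulvirenti, From vortex layers to vortex sheets, \emph{SIAM J. Appl. Math.} 52 (1992), 1041--1056.

\bibitem{CCVW} G. Chen, J. Cheng, A. F. Vasseur and Y. Wang, Uniqueness and stability of planar shock wave to 2D compressible Euler equations in the vanishing viscosity limit of compressible Navier-Stokes equations, arXiv:2610.10341.

\bibitem{CKV} G. Chen, M.-J. Kang and A. F. Vasseur, From Navier-Stokes to BV solutions of the barotropic Euler equations, arXiv:2401.09305.

\bibitem{CP} G.-Q. Chen and M. Perepelitsa, Vanishing viscosity limit of the Navier-Stokes equations to the Euler equations for compressible fluid flow, \emph{Comm. Pure Appl. Math.} 63 (2010), 1469--1504.

\bibitem{CDK} E. Chiodaroli, C. De Lellis and O. Kreml, Global ill-posedness of the isentropic system of gas dynamics, \emph{Comm. Pure Appl. Math.} 68 (2015), 1157--1190.

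\bibitem{CS} J.-F. Coulombel and P. Secchi, Nonlinear compressible vortex sheets in two space dimensions, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008), 85--139.

\bibitem{CF} R. Courant and K. O. Friedrichs, \emph{Supersonic Flow and Shock Waves}, Interscience, New York, 1948.

\bibitem{EFM} A. Enciso, A. J. Fern\'andez and D. Meyer, Desingularization of vortex sheets for the 2D Euler equations, arXiv:2505.18655; Vortex-sheet desingularization for three-dimensional ideal fluids, arXiv:2607.19233.

\bibitem{G} D. Gilbarg, The existence and limit behavior of the one-dimensional shock layer, \emph{Amer. J. Math.} 73 (1951), 256--274.

\bibitem{GX} J. Goodman and Z. Xin, Viscous limits for piecewise smooth solutions to systems of conservation laws, \emph{Arch. Rational Mech. Anal.} 121 (1992), 235--265.

\bibitem{GMWZ1} O. Gu\`es, G. M\'etivier, M. Williams and K. Zumbrun, Multidimensional viscous shocks II: the small viscosity limit, \emph{Comm. Pure Appl. Math.} 57 (2004), 141--218.

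\bibitem{GMWZ2} O. Gu\`es, G. M\'etivier, M. Williams and K. Zumbrun, Navier-Stokes regularization of multidimensional Euler shocks, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 39 (2006), 75--175.

\bibitem{H} E. Harabetian, A convergent series expansion for hyperbolic systems of conservation laws, \emph{Trans. Amer. Math. Soc.} 294 (1986), 383--424.

\bibitem{HL} D. Hoff and T.-P. Liu, The inviscid limit for the Navier-Stokes equations of compressible, isentropic flow with shock data, \emph{Indiana Univ. Math. J.} 38 (1989), 861--915.

\bibitem{HX} F. Huang and L. Xu, Nonlinear stability of planar shock waves for the Navier-Stokes-Fourier equations in $\bbr^3$, arXiv:2611.11383.

\bibitem{HLZ} J. Humpherys, G. Lyng and K. Zumbrun, Multidimensional stability of large-amplitude Navier-Stokes shocks, \emph{Arch. Ration. Mech. Anal.} 226 (2017), 923--973.

\bibitem{KV} M.-J. Kang and A. F. Vasseur, Uniqueness and stability of entropy shocks to the isentropic Euler system in a class of inviscid limits from a large family of Navier-Stokes systems, \emph{Invent. Math.} 224 (2021), 55--146.

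\bibitem{KVW} M.-J. Kang, A. F. Vasseur and Y. Wang, Uniqueness of a planar contact discontinuity for 3D compressible Euler system in a class of zero dissipation limits from Navier-Stokes-Fourier system, arXiv:2002.06412.

\bibitem{K} S. Kawashima, \emph{Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics}, Thesis, Kyoto University, 1983.

\bibitem{LWW1} L.-A. Li, D. Wang and Y. Wang, Vanishing viscosity limit to the planar rarefaction wave for the two-dimensional compressible Navier-Stokes equations, arXiv:1902.11166.

\bibitem{LWW2} L.-A. Li, D. Wang and Y. Wang, Vanishing dissipation limit to the planar rarefaction wave for the three-dimensional compressible Navier-Stokes-Fourier equations, arXiv:2101.04291.

\bibitem{M} A. Majda, The stability of multidimensional shock fronts, \emph{Mem. Amer. Math. Soc.} 41 (1983), no. 275.

\bibitem{N} A. I. Neishtadt, The separation of motions in systems with rapidly rotating phase, \emph{J. Appl. Math. Mech.} 48 (1984), 133--139.

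\bibitem{P} K. J. Palmer, Exponential dichotomies and transversal homoclinic points, \emph{J. Differential Equations} 55 (1984), 225--256.

\bibitem{R} F. Rousset, Viscous approximation of strong shocks of systems of conservation laws, \emph{SIAM J. Math. Anal.} 35 (2003), 492--519.

\bibitem{SC} M. Sammartino and R. E. Caflisch, Zero viscosity limit for analytic solutions of the Navier-Stokes equation on a half-space, I and II, \emph{Comm. Math. Phys.} 192 (1998), 433--461 and 463--491.

\bibitem{T} V. M. Teshukov, Decay of an arbitrary discontinuity on a curvilinear surface, \emph{J. Appl. Mech. Tech. Phys.} 21 (1980), 261--267.

\bibitem{VH} A. I. Vol'pert and S. I. Hudjaev, On the Cauchy problem for composite systems of nonlinear differential equations, \emph{Math. USSR-Sb.} 16 (1972), 517--544.

\bibitem{Wa} C. Wagschal, Le probl\`eme de Goursat non lin\'eaire, \emph{J. Math. Pures Appl.} 58 (1979), 309--337.

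\bibitem{WWWZ} C. Wang, Y. Wang, W. Wu and Z. Zhang, Long-wave spectral instability of shear layers for the compressible Euler equations, arXiv:2608.15730.

\bibitem{W} Yujie Wang, Vanishing dissipation limit to planar Euler shock for the full compressible Navier-Stokes equations in $\bbr^3$, arXiv:2611.21130.

\bibitem{X} Z. Xin, Zero dissipation limit to rarefaction waves for the one-dimensional Navier-Stokes equations of compressible isentropic gases, \emph{Comm. Pure Appl. Math.} 46 (1993), 621--665.

\end{thebibliography}

\end{document}
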